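\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\kd}{\mathsf{d}}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\title[The conjectures of Weyl and Ivrii]{Two-term spectral asymptotics on smooth sets:\\ the conjectures of Weyl and Ivrii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that periodic billiard trajectories in a smooth Euclidean domain of any dimension have measure zero. Consequently, the eigenvalue counting functions of the Dirichlet, Neumann and Robin Laplacians have two-term asymptotics on every bounded smooth set, without averaging and without a dynamical assumption. The proof determines all relations between reflections in curved mirrors.
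\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^d$, $d\geq2$, be bounded and open, and let $-\Delta_\Omega^{(\sigma)}$ be the Robin Laplacian, that is, the operator associated with the form
$$
\int_\Omega|\nabla u|^2\,dx+\int_{\partial\Omega}\sigma|u|^2\,d\mathcal H^{d-1}\,,\qquad u\in H^1(\Omega)\,.
$$
Frank and Larson \cite{FL1,FL2} showed that on Lipschitz sets the Riesz means $\Tr(-\Delta_\Omega^{(\sigma)}-\lambda)_-^\gamma$ have two-term asymptotics for every $\gamma>0$. At the endpoint $\gamma=0$ the Riesz mean becomes the number $N(\lambda,-\Delta_\Omega^{(\sigma)})$ of eigenvalues below $\lambda$. The corresponding statement goes back to a conjecture of Weyl from 1913 \cite{We} and has remained open even for smooth sets; see \cite[Open Problem 6]{Kr}. Our first main result settles it. We write $L^{\rm sc}_{0,d}=(4\pi)^{-d/2}/\Gamma(1+\frac d2)$.

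\begin{theorem}\label{weyl}
Let $d\geq2$ and let $\Omega\subset\R^d$ be a bounded open set with $C^\infty$ boundary. Let $\sigma\in L^p(\partial\Omega)$ with $p>2(d-1)$ and $\sigma_-\in L^\infty(\partial\Omega)$. Then, as $\lambda\to\infty$,
$$
N(\lambda,-\Delta_\Omega^{(\sigma)})=L^{\rm sc}_{0,d}|\Omega|\lambda^{\frac d2}+\frac14L^{\rm sc}_{0,d-1}\mathcal H^{d-1}(\partial\Omega)\lambda^{\frac{d-1}2}+o(\lambda^{\frac{d-1}2})\,.
$$
For the Dirichlet Laplacian the same holds with $-\frac14$ in place of $\frac14$.
\end{theorem}

Ivrii \cite{Iv} proved these asymptotics in the Dirichlet and Neumann cases, provided that the periodic billiard trajectories in $\Omega$ have measure zero. He conjectured that this condition always holds. This is our second main result.

\begin{theorem}\label{ivrii}
Let $d\geq2$ and let $\Omega\subset\R^d$ be open with piecewise $C^\infty$ boundary. Then the set of $(x,u)\in\Omega\times\mathbb S^{d-1}$ whose billiard trajectory is periodic has measure zero.
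\end{theorem}

As usual, trajectories reflect transversally at smooth boundary points. We assume no convexity, curvature condition, analyticity or genericity. Theorem \ref{ivrii} was known for period three \cite{Ry,Vo}, for period four in the plane \cite{GK}, for generic domains \cite{PS}, and for special classes such as convex analytic domains \cite{SV}. Our proof uses infinite smoothness, and we make no claim about Lipschitz sets.

Both theorems follow from a local result. For a point $y$ of a hypersurface, $R_y$ denotes the reflection of $\R^d$ in the tangent hyperplane at $y$.

\begin{theorem}\label{mirrors}
Let $M_1,\dots,M_k$ be $C^\infty$ hypersurfaces in $\R^d$. For $l_0$ in an open set of lines, let $y_i\in l_{i-1}\cap M_i$ be transversal intersection points depending smoothly on $l_0$, where $l_i=R_{y_i}l_{i-1}$. Then $R_{y_k}\cdots R_{y_1}$ is the identity for almost every $l_0$ with $l_k=l_0$.
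\end{theorem}

By the triangle inequality, this also shows that the rays which continue along their original oriented line after at least one reflection have measure zero. This is Plakhov's invisibility conjecture for smooth mirrors; see \cite{Pl}.

\begin{proof}[Proof of Theorems \ref{weyl} and \ref{ivrii}, given Theorem \ref{mirrors}]
For a closed trajectory of length $L$ through $(x,u)$, the product of the reflections maps $x+Lu$ to $x$, so it is not the identity. Countably many configurations as in Theorem \ref{mirrors} cover all trajectories. This gives Theorem \ref{ivrii} and, by Ivrii's theorem, the Dirichlet and Neumann cases of Theorem \ref{weyl}.

Write $N_\sigma(\lambda)=N(\lambda,-\Delta_\Omega^{(\sigma)})$. By \cite[Theorem 2]{FL2}, under our assumptions on $\sigma$ we have $\int_{-\infty}^\lambda(N_0-N_\sigma)=C\lambda^{d/2}+o(\lambda^{d/2})$ with a constant $C$. Hence, for fixed $\epsilon>0$, the averages of $N_0-N_\sigma$ between $\lambda$ and $\lambda\pm\epsilon\sqrt\lambda$ are $o(\lambda^{(d-1)/2})$. Since $N_\sigma$ is monotone and $\epsilon$ is arbitrary, the Robin case follows.
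\end{proof}

Let us describe the proof of Theorem \ref{mirrors}. At a density point the identity $l_k=l_0$ holds between formal power series. We show that, after obvious simplifications, each reflection point is as independent of the preceding ones as it can be. This is incompatible with such an identity. The independence comes from monodromy around tangent lines. It fails only if two mirrors commute, which happens for confocal quadrics and when the reflections in one mirror are symmetries of the other.

The use of complex mirrors for this problem, and the role of confocal conics in it, are due to Glutsyuk \cite{G1}. Our monodromy argument extends the uniform position principle \cite{Ha}. Lemma \ref{dich} is in the spirit of \cite{FJM}, the pair of involutions in Subsection \ref{sec:graze} is that of Melrose \cite{Me}, and Lemma \ref{berger} is a version of Berger's theorem on caustics \cite{Be,G2} for degenerate mirrors. In one step we rely on the solution of the polynomial Birkhoff conjecture by Bialy--Mironov and Glutsyuk \cite{BM,G3}, stated below as Theorem \ref{bmg}.

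\section{Formal mirrors}

In this section we set up the algebraic framework and prove some general independence statements.

\subsection{Types and chains}

We treat Euclidean and spherical geometry together. Let $V$ be the complexification of a real vector space of dimension $n+2\geq3$. Let $\cA$ be a real positive semidefinite form on $V^*$ with kernel of dimension at most one, also regarded as a map $V^*\to V$. Points and (unoriented) lines are those of $\PP(V)$. A hyperplane $\tau\in V^*$ is \emph{isotropic} if $\cA(\tau,\tau)=0$. Otherwise it defines the reflection $x\mapsto x-2\tau(x)\cA\tau/\cA(\tau,\tau)$. For $\R^d$ we have $n=d-1$, $V^*$ consists of the affine functions and $\cA(\tau,\tau)=|\nabla\tau|^2$.

An \emph{$m$-field} is a field $F\supset\C$ with an $m$-dimensional $F$-vector space of $\C$-linear derivations that has a commuting basis. We write $df$ for the functional $\partial\mapsto\partial f$. The \emph{rank} of a tuple, point or line is the dimension of the span of the differentials of its affine coordinates. Derivations extend to algebraic extensions and to free composita, and we pass to these without comment.

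Taylor expansion embeds $F$ in $F[[z_1,\dots,z_m]]$. A tuple thereby becomes a formal map of constant rank and sweeps out a smooth formal variety, its \emph{germ}. If $f$ is a tuple of Puiseux series in $t$ without negative powers over an $m$-field, we denote its constant term by $\bar f$. The constant rank theorem gives:
\begin{equation}\label{cr}
\text{if $f$ and $\bar f$ have the same rank, then $f$ lies on the germ of $\bar f$.}
\end{equation}

Let $h(x_1,\dots,x_n)$ be a real, non-affine formal power series, whose graph lies in a real affine chart. Its \emph{type} $a$ is the isomorphism class of the $n$-field $K_a$ generated over $\C$ by $x$, $h$ and all derivatives of $h$, together with the point $(x,h)$. The constants of $K_a$ are $\C$. A \emph{point of type $a$} is an embedding of $K_a$ into a field, subject to the chain rule if that field has derivations. We denote it by its position $y$, and write $B\gen y$ for the compositum of a field $B$ with the image of $K_a$. If $y$ has rank $n$, the position determines the embedding.

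Such a point carries a formal hypersurface, a non-isotropic tangent hyperplane $\tau$, a reflection $R_y$, and a second fundamental form, whose rank we denote by $r_a\geq1$. The hyperplane $\tau$ is tangent along its \emph{fibre} $\{z:\tau(z)=d\tau(z)=0\}$, a projective space of dimension $n-r_a$. Let $Z_a\subset\PP(V^*)$ be the Zariski closure of $\tau$ over $\C$ and let $U_a\subset V^*$ be its span. This is a real subspace of dimension at least three. The mirror is the preimage of a mirror in the geometry $V/U_a^\perp$. A pair of types is \emph{planar} if $U_a=U_b$ has dimension three.

A type is \emph{algebraic} if $y$ lies on a hypersurface defined over $\C$, and \emph{transcendental} otherwise. We use Fubini's theorem \cite[Chapter 3]{IL}, which, being a statement about differential equations, applies to formal germs.

\begin{itemize}
\item[(F)] If $r_a\geq2$ and all asymptotic lines at $y$ have intersection multiplicity at least four, then $a$ is a quadric.
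\end{itemize}

Consider sequences $l_0,y_1,l_1,\dots,y_k,l_k$, where $y_i$ is a point of type $a_i$ at which $l_{i-1}$ is transversal, and $l_i=R_{y_i}l_{i-1}$. All the $l_i$ have the same rank. If this rank is $2n$, in a $2n$-field, we speak of a \emph{chain} with word $a_1\cdots a_k$. On a line $l$ of rank $2n$, every point $y$ of type $a$ is transversal and has rank $n$, and $\C(l)\gen y$ is a rational function field over $K_a$. We call $y$ \emph{generic} over $B\supset\C(l)$ if $\C(l)\gen y$ and $B$ are algebraically independent over $\C(l)$.

If $a$ is transcendental, then $\C(l)\gen y/\C(l)$ is a regular extension, by Bertini's irreducibility theorem \cite{Jo}. Hence a generic point is unique up to isomorphism over $B$. If $a$ is algebraic, then the Galois group over $\C(l)$ of the points of type $a$ on $l$ is the full symmetric group \cite{Ha}.

\subsection{Independence}

For a subfield $B$ of a $2n$-field $F$, let $N_B$ be the space of those $F$-linear combinations of the K\"ahler differentials $\kd b\in\Omega_{F/\C}$, $b\in B$, that annihilate the derivations of $F$. We put $N_y=N_{\C\gen y}$.

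\begin{lemma}\label{two}
If $K$ and $K'$ are $n$-fields with constants $\C$, then $K\otimes_\C K'$ has no nontrivial ideal invariant under all $2n$ derivations. In particular, if two points $y,y'$ have joint rank $2n$, then $\C\gen y$ and $\C\gen{y'}$ are linearly disjoint over $\C$ and $N_y\cap N_{y'}=0$. Two distinct points on a line of rank $2n$ are generic over each other.
\end{lemma}

\begin{proof}
Take an element $\sum f_i\otimes g_i\neq0$ of the ideal with fewest terms and with $f_1=1$. Differentiating shows that the $f_i$ are constant, so the element is a unit. The last assertion follows by counting transcendence degrees of finitely generated subfields, since the two points determine the line.
\end{proof}

\begin{lemma}\label{dich}
Let $B\subset F$ be algebraically closed $2n$-fields with constants $\C$. Let $w$ be a point of transcendental type in $F$, lying on a line $l$ of rank $2n$ defined over $B$. Then $w$ is either defined over $B$ or generic over $B$.
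\end{lemma}

\begin{proof}
Let $K$ be the field of all $f\in F$ with $df$ in the span of $dw$. It is an $n$-field with constants $\C$, and $N_K=N_{K(l)}$ is spanned by the forms $\kd f-\sum\partial_if\,\kd w_i$. It suffices to show that $\mathcal R=N_K\cap N_B$ vanishes when $w$ is not defined over $B$. Recall that a subspace of $F\otimes_kW$ that is stable under a family of derivations with field of constants $k$ is spanned by vectors in $W$.

The Lie derivatives along those derivations of $F$ that fix $w$ kill the above forms and preserve $N_B$. So $\mathcal R$ is spanned by forms $\eta\in\Omega_{K/\C}$. Now let $\delta$ be any derivation of $F$ over $B$. Since $\eta(\delta)=0$, the form $L_\delta\eta=\iota_\delta\kd\eta$ belongs to $F\Omega_{K/\C}$. It also belongs to $N_B$, which has a basis defined over $B$. Thus $\mathcal R$ is stable under all $L_\delta$, and is spanned by forms in $\Omega_{B/\C}$.

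In the fraction field of $F\otimes_BF$ these forms lie in both copies of $N_K$. The two copies of $w$ are distinct points of $l$, so the forms vanish by Lemma \ref{two}.
\end{proof}

\subsection{Complexes and ramification}\label{sec:compl}

A \emph{complex} is a line of rank $2n-1$ in a $(2n-1)$-field. It is \emph{algebraic} if it is the generic point of a hypersurface of the Grassmannian defined over $\C$. A \emph{path} is defined like a chain, but consists of complexes, and its consecutive points are required to be distinct.

A \emph{contact element} of a line $l$ is a pair $x\in l\subset\pi$ of a point and a hyperplane with $\pi(dx)=0$. Equivalently, the covector $x\otimes\pi$ on the tangent space $\operatorname{Hom}(l,V/l)$ of the Grassmannian annihilates $dl$. A contact element has rank at most $n$, and a complex has at most one. The generic tangent line at a point $x$ of type $a$ and rank $n$ is the \emph{tangent complex} $G_a$. Its contact element is $x$ with its tangent hyperplane. Hence $G_a$ determines $a$, and it is algebraic if and only if $a$ is.

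Every path over an algebraically closed field $\LL$ lifts to a chain over $\LL[[t]]$: we move $l_0$ transversally to the complex, and each $y_i$ along its germ. The reflections are local isomorphisms, so all $l_i$ move transversally. If $l_0=G_a$, then the lifted line meets the germ at the contact point in two points $w,w^\dagger$, which are exchanged by $\sqrt t\mapsto-\sqrt t$.

\begin{lemma}\label{ram}
Let $l$ be a lift to $\LL[[t]]$ of a complex $\bar l$, and let $w\in l$ be a point of type $a$ over the Puiseux series. If $\bar w$ has rank $n$, then it has type $a$ and $w$ lies on its germ. If $w$ is not defined over $\LL((t))$, then $\bar l$ has a contact element with point $\bar w$.
\end{lemma}

\begin{proof}
The first claim is \eqref{cr}. If in this case $\bar l$ is transversal at $\bar w$, then $w$ is defined over $\LL[[t]]$ by the implicit function theorem. Otherwise $\bar l$ is tangent at $\bar w$. Finally, if $\bar w$ has rank less than $n$, then $\bar l$ and $d\bar w$ lie in a hyperplane.
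\end{proof}

We write $\equiv$ for equality modulo squares. For a rational function $\gamma$ of a line, $\Br\gamma$ is the set of algebraic complexes along which $\gamma$ has odd order. For algebraic $a$, let $\Delta_a$ be the discriminant of the points of type $a$ on a line. By Lemma \ref{ram}, all members of $\Br\Delta_a$ have contact elements, and $G_a$ is the only tangent complex among them. In particular, the $\Delta_a$ are independent modulo squares.

Now let $a$ be transcendental and let $B$ be a $2n$-field with a line $l$ of rank $2n$. The line $G_a$ is generic over $\C$, so we may take for $\LL$ the algebraic closure of a free compositum over $\C(l)$ of $B$ and the field of $G_a$. Taylor expansion in a transversal direction embeds $B$ in $\LL[[t]]$. We call this the \emph{grazing model}. A transcendence basis of $B/\C(l)$ has constant terms that are independent over the field of $G_a$. By Lemma \ref{two}, $w$ and $w^\dagger$ are therefore generic and independent over $B$. It follows that
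\begin{equation}\label{graze}
\text{a point algebraic over $B\gen w$, but not over $B$, is not defined over $\LL((t))$.}
\end{equation}
Indeed, otherwise it would also be algebraic over $B\gen{w^\dagger}$.

We call two points of transcendental types \emph{linked} over $B$ if both are generic over $B$ and each is algebraic over the field generated by $B$ and the other.

\begin{lemma}\label{rigid}
Let $B_0\subset B$ be $2n$-fields. If $x$ and $w$ are linked over $B$ and their lines are defined over $B_0$, then $B_0\gen x=B_0\gen w$.
\end{lemma}

\begin{proof}
First, linked points $w,w_1$ of the same type on the same line coincide. Indeed, in the grazing model, \eqref{graze} and Lemma \ref{ram} give $w_1\in\{w,w^\dagger\}$, and $w^\dagger$ is not linked to $w$.

Now let $(B^*,w^*)$ be any conjugate of $(B,w)$ over $B_0\gen x$ in a free compositum. Then $w$ and $w^*$ are linked over $BB^*$, so they coincide. Hence $w$ is defined over $B_0\gen x$, and vice versa.
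\end{proof}

\subsection{Commuting types}

We say that $a$ is \emph{symmetric under} $b$ if, for a point $x$ of type $a$ with tangent hyperplane $\pi$, the vector $\cA\pi$ is a multiple of $x$ modulo $U_b^\perp$. Evaluating $\pi$ on this vector shows that $a\neq b$. Two distinct types are \emph{confocal} if $U_a=U_b$ and $Z_a,Z_b$ are quadric hypersurfaces of $\PP(U_a)$ in a pencil containing $\cA$. We say that $a$ and $b$ \emph{commute} if they are confocal or if one is symmetric under the other.

\begin{lemma}\label{exchange}
Let $a$ and $b$ commute. For every chain with word $ab$ there is a chain with word $ba$ that has the same initial line and the same product of reflections. Moreover, if $l,y,l'$ is a chain with word $b$, then the points of type $a$ on $l$ and on $l'$ are in a bijection defined over $\C(l)\gen y$.
\end{lemma}

\begin{proof}
Let $a$ be symmetric under $b$, and let $x$ and $y$ have types $a$ and $b$. The mirror $a$ is tangent to the orbits of the group generated by the reflections in hyperplanes from $U_b$. These orbits are irreducible, so $R_yx$ has type $a$. Moreover, $R_x$ does not change the image in $V/U_b^\perp$ of a line through $x$, and the points of type $b$ on a line depend only on this image. This gives both bijections, and $R_yR_x=R_{R_yx}R_y$.

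The confocal case is the classical double reflection theorem \cite{DR}. We recall the proof, in the geometry $V/U_a^\perp$. Let the two dual forms be $\cB_1$ and $\cB_2=\cB_1-\cA$. Let the middle line pass through $x_i=\cB_i\tau_i$, where $\cA(\tau_i,\tau_i)=1$, and let $R_i$ be the reflection in $\tau_i$. The other tangent hyperplanes in the pencil of $\tau_1,\tau_2$ are
$$
\tau_1'=\tau_1-2\cB_1(\tau_1,\tau_2)\tau_2\,,\qquad \tau_2'=\tau_2+2\cB_2(\tau_1,\tau_2)\tau_1\,.
$$
They have the same bisectors, so $R_2R_1=R_1'R_2'$. Moreover, $\cB_2\tau_2'=R_1x_2+2\tau_1(x_2)x_1$ lies on the incoming line, and likewise $\cB_1\tau_1'$ lies on the outgoing line.
\end{proof}

\section{Freeness of chains}

In this section we prove Theorem \ref{mirrors}, assuming the following criterion, whose proof occupies Section \ref{sec:crit}.

\begin{proposition}\label{crit}
Let $j$ and $c$ be types that are not one and the same quadric. Let $r\geq1$, with $r=1$ if $c$ is transcendental. Assume that
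\begin{itemize}
\item[(H)] every path with word $c^{2r}$ starting at $G_j$ ends at a complex with a contact element.
\end{itemize}
Assume also one of the following.
\begin{itemize}
\item[(A)] The complexes that can be reached from $G_j$ by paths with words $c^q$, $q\geq0$, are algebraic and finite in number.
\item[(T)] The type $j$ is transcendental. For every chain with word $c^{2r}$ and distinct consecutive points, generating a field $F$, there are generic points $w,w'$ of type $j$ on its first and last lines with $F\gen w=F\gen{w'}$.
\end{itemize}
Then $j$ and $c$ commute.
\end{proposition}

\subsection{Reduction to two independence statements}

A \emph{run} of a word is a maximal block of equal letters. A word is \emph{gathered} if no two runs of a letter are separated only by letters commuting with it. Given a chain, the \emph{available} points of type $j$ are those on its last line other than its last reflection point. For algebraic $j$ there are at least two of them, except when a run of a quadric is continued.

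A \emph{generic chain} is obtained by choosing successively an available point for each algebraic letter and a generic point for each transcendental letter. For a gathered word $A$, the next proposition shows inductively that its field $F_A$ is unique up to isomorphism. In particular, it can be built in either direction.

\begin{proposition}\label{alg}
Let $Aj$ be gathered and let $j$ be algebraic. Then the Galois group over $F_A$ of the available points of type $j$ is the full symmetric group.
\end{proposition}

\begin{proposition}\label{trans}
Let $aAj$ be gathered and let $a,j$ be transcendental. Then there are no distinct points of types $a$ and $j$, on the first and last lines of the generic chain with word $A$, that are linked over $F_A$.
\end{proposition}

We first explain how these imply the theorem.

\begin{proof}[Proof of Theorem \ref{mirrors}]
At a density point of the set $\{l_k=l_0\}$, the identity $l_k=l_0$ holds between Taylor series. Mirrors with affine Taylor series give constant reflections, which we remove by unfolding. We obtain a chain in a $2n$-field with constants $\C$ whose last line is $g^{-1}l_0$, for a constant isometry $g$. The original product of reflections is $g$ times that of the chain.

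Among all chains with the same initial line and the same product, choose one with fewest reflections and then with fewest runs. Its consecutive points are distinct, and its word is gathered by Lemma \ref{exchange}.

This chain is generic. Otherwise let $w$ be its first point of transcendental type that is not generic over the preceding ones. By Lemma \ref{dich}, $w$ is algebraic over them. Take the shortest segment preceding $w$ over which it is algebraic. Let $aA$ be its word and $x$ its first point. Then $a$ is transcendental, and Lemma \ref{dich} shows that $x$ and $w$ are linked over $F_A$. This contradicts Proposition \ref{trans}.

Suppose that the chain is not empty. Its last point is the intersection of its last two lines, so it is defined over the field of the preceding points. By Proposition \ref{alg}, this is possible only if the word ends with a run $c^r$ of a quadric. In that case the two choices for the first point of the run are conjugate, so they lead to the same last line. The generic chain with word $c^{2r}$ then returns to its initial line. This is false near a tangent line, by \eqref{step} below.

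So the chain is empty. Then $g$ fixes a generic line and is the identity.
\end{proof}

\subsection{Algebraic mirrors}

One configuration of conics requires a separate computation. Let $n=1$, identify a conic $c$ with $\PP^1$, and let $T\colon(y_0,y_1)\mapsto(y_1,y_2)$ be its billiard map on chords. Let $e$ be a conic, not confocal with $c$, such that $\Delta_c$ is a square on $G_e$. The chords belonging to $G_e$ form the graphs of a M\"obius map $\mu\neq\mu^{-1}$ and of its inverse. We call such graphs \emph{exceptional}.

\begin{lemma}\label{conics}
Let $W$ be exceptional. All powers of $T$ are local isomorphisms at the generic point of $W$, and $T^qW$ is not exceptional for $q\neq0$.
\end{lemma}

\begin{proof}
We use a general coordinate on $\PP^1$. The confocal pencil gives a first integral $I$, the quotient of $\cA$ and the dual form of $c$. On the chord $(y,y+v)$ it has the form
$$
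I=g(y)v^{-2}+\tfrac12g'(y)v^{-1}+h(y)
$$
with polynomials $g$ and $h$. The roots of $g$ are the four points with isotropic tangent. They are simple and non-real, with two exceptions: a circle has two conjugate double roots, and a parabola has one real double root.

The set of fixed points of $\mu$ is invariant under conjugation. Consider $I$ on $W$ at such a point.
\begin{itemize}
\item If $g\neq0$ there, $I$ has a pole of order at least two.
\item At a simple root of $g$, it has a simple pole, since the multiplier is not $-1$.
\item At a double root that is a double fixed point, it has a double pole.
\item At a double root that is a simple fixed point, $I-h$ is finite and nonzero.
\end{itemize}
Since $I$ is not constant on $W$, its degree is therefore at least two.

Regard the $y_i$ as functions on $W$ and put $v_i=y_{i+1}-y_i$. None of the $g(y_i)$ vanishes identically, since otherwise $y_{i-1},\dots,y_0$ would be rational functions of $I$. This proves the first claim. By Vieta's formulas,
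$$
\frac1{v_i}-\frac1{v_{i-1}}=-\frac{g'(y_i)}{2g(y_i)}\,,\qquad \frac{g(y_i)}{v_iv_{i-1}}=I-h(y_i)\,.
$$
Hence the forms $\xi_i=d(y_i+y_{i+1})/v_i$ satisfy $\xi_i-\xi_{i-1}=-d\log(I-h(y_i))$. At the fixed points of $\mu$ both solutions $v$ of the quadratic equation vanish, so all $y_i$ coincide there.

If $T^qW$ were exceptional, then by symmetry $v_0$ and $v_q$ would have the same zeros. The residues at these zeros add up to $0$ both for $\xi_0$ and for $\xi_q$, since the other two poles have residues $\pm1$. But the two sums differ by $q\deg I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alg}]
We prove two statements simultaneously by induction on the length of a gathered word $A$.
\begin{itemize}
\item[(a)] The proposition holds for $A$. Moreover, if $A=aA_1$ with $a$ algebraic, then the splitting fields over $F_{A_1}$ of the available points of types $a$ and $j$ at the two ends are linearly disjoint, unless $A_1$ is empty and $a=j$.
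\item[(b)] Write $A=A'c^r$, where $c^r$ is the last run if $c$ is algebraic and the last letter otherwise. Let $\gamma=\prod_{j\in J}\Delta_j$, where $J$ is a set of algebraic types, not containing $c$ if $c$ is a quadric. If the value of $\gamma$ on the last line is congruent in $F_A$ to some $\delta\in F_{A'}$, then all $j\in J$ commute with $c$.
\end{itemize}

\emph{Step 1. Consequences of (b).} In the tower defining $F_A$, a non-square can become a square only in a step with exactly two available points, and it is then congruent to the discriminant of that step. For a non-quadric $c$, such a step continues a run, and $c$ does not commute with itself. So (b), for shorter words, gives
\begin{equation}\label{k1}
\text{a run of a non-quadric turns no non-square into a square.}
\end{equation}

Next let $\delta\in\C(l_0)$ be congruent in $F_A$ to $\Delta_j$ of the last line. Here $Aj$ is gathered and has at least two available points. By (b) and Lemma \ref{exchange}, we can replace the last line by the one before the last run. By \eqref{k1}, the congruence then holds in the smaller field, possibly after multiplication by $\Delta_c$ if $c$ is a quadric. Continuing in this way, we find
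\begin{equation}\label{k2}
\delta\equiv\prod_{e\in S}\Delta_e\quad\text{in }\C(l_0)\,.
\end{equation}
The set $S$ consists of $j$ and some quadrics from $A$. Its members commute with each other and with all letters preceding them. In particular, every $\delta\in\C(l_0)$ that is a square in $F_A$ has the form \eqref{k2} with a set $S$ of such quadrics.

\emph{Step 2. Proof of (a).} The case of the empty word is uniform position. Let $A=aA_1$. A regular extension does not change Galois groups, so let $a$ be algebraic. Both groups over $F_{A_1}$ are symmetric by induction. If the splitting fields are not linearly disjoint, they share their quadratic subfield, so $\Delta_a\equiv\Delta_j$. By \eqref{k2} and the independence of discriminants, $a=j$ commutes with all letters of $A_1$. As the word is gathered, $A_1$ is empty, and uniform position applies.

\emph{Step 3. Descent for non-quadrics.} We turn to (b). Let $E$ be the field of the line between $A'$ and $c^r$, and put $L=F_{A'}$ and $R=F_{c^r}$. We claim that, if $c$ is not a quadric, then $\gamma$ is congruent in $R$ to an element of $E$.

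If $c$ is transcendental, then $R/E$ is regular and $\gamma$ becomes a square after an extension of the base field $E$. This gives the claim.

If $c$ is algebraic, we remove the points of $A'$ one at a time from the far end. So write $L=L_1\gen z$. We show that $\delta$ can be replaced by an element of $L_1$. If $z$ has transcendental type, the previous argument applies. Otherwise let $\hat L$ be the splitting field of $z$ over $L_1$, which is linearly disjoint from $L_1R$ by (a). Write $\delta\gamma=f(z)^2$. For conjugates $z\neq z'$, the element $\beta(z,z')=\delta(z)\delta(z')$ is a square in $\hat LR$.

In fact it is a square in $\hat L$. If $z$ has two conjugates, this is \eqref{k1}. If it has at least three, suppose that $\beta$ first becomes a square in some step of the run. By (a), this step is quadratic. Just before it, $\beta(z,z')$, $\beta(z',z'')$ and $\beta(z,z'')$ are all congruent to its discriminant. This is impossible, as their product is a square.

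Thus $f(z')/f(z)\in\hat L$. Choose $h\in L$ such that the trace $\lambda$ of $hf$ to $L_1R$ is nonzero. Then $f/\lambda\in\hat L\cap LR=L$, and so $\delta\equiv\lambda^2/\gamma\in L\cap L_1R=L_1$.

Now lift a path with word $c^{2r}$ to $\LL[[t]]$ and apply the claim to its two halves. We obtain:
\begin{equation}\label{par}
\text{a path with word $c^{2r}$ that starts in $\Br\gamma$ ends in $\Br\gamma$.}
\end{equation}

\emph{Step 4. Descent for quadrics.} If $c$ is a quadric, then $R=E(\sqrt{\Delta_c})$, and the norm $\gamma\bar\gamma\in E$ is a square in $L$. Here $\bar\gamma$ is the value of $\gamma$ at the end of the opposite run. By \eqref{k2}, $\gamma\bar\gamma\equiv\prod_S\Delta_e$ with commuting quadrics $e\neq c$. Since this is a norm, $\Delta_c$ is a square on each $G_e$, and $\prod_S\Delta_e$ is a square on $G_c$.

Let $(x,\pi)$ be the contact element of $G_e$. On the lines through $x$ in $\pi$, the quadratic form $\Delta_c$ has rank one. So the equation of $c$ has rank two on $\pi$. Hence either the pair $e,c$ is planar, or $\dim U_c=4$ and $Z_e$ is a conic in $Z_c$. Two types of the second kind do not commute, since their spaces $U_e$ are neither equal nor orthogonal. So in the second case $S=\{e\}$. Then $\Delta_e$ is a square on $G_c$, and the same reasoning gives $U_c\subset U_e$, which is absurd.

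Thus all pairs $e,c$ are planar. Suppose that some $e$ is not confocal with $c$, and let $W$ be one of its exceptional graphs. Let $\epsilon_q$ be the order of $\gamma$ along the preimage of $T^qW$. By Lemma \ref{conics}, only finitely many $\epsilon_q$ are nonzero, and $\epsilon_{q+r}+\epsilon_{q-r}$ is odd exactly for $q=0$. Summing over $q$ gives a contradiction.

So each $e$ is confocal with $c$, and reflection in $c$ maps $G_e$ to itself. Therefore \eqref{par} holds for all paths that do not start at one of the $G_e$.

\emph{Step 5. Conclusion.} Let $j\in J$. We may assume that $j$ is not confocal with $c$. Since $G_j\in\Br\gamma$, \eqref{par} gives (H). If $c$ is transcendental, (A) is immediate from the claim in Step 3. If $c$ is algebraic, the complexes reachable from $G_j$ form a connected, locally finite graph. If it were infinite, it would have a vertex at distance $2r$ from the finite set $\Br\gamma$, contrary to \eqref{par}. So (A) holds, and Proposition \ref{crit} gives (b).
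\end{proof}

\subsection{Transcendental mirrors}

\begin{proof}[Proof of Proposition \ref{trans}]
We use induction on the length of $A$. For the empty word the claim is Lemma \ref{two}. Write $A=A'c^r$ as in (b), and suppose that linked points exist.

Chains with word $c^{2r}$ and distinct consecutive points are generic, by Proposition \ref{alg} or Lemma \ref{two}. Attach a generic chain with word $A'$ to the middle line of such a chain. Each half extends it to a generic chain with word $A$. A generic point of type $a$ at its far end is therefore linked to points $w,w'$ of type $j$ at both ends of $c^{2r}$. Lemma \ref{rigid} gives (T).

To prove (H) for algebraic $c$, lift the given path and apply \eqref{graze} and Lemma \ref{ram} to $w'$. For transcendental $c$, the grazing model gives (H) in the same way for generic choices of the two reflection points. Having a contact element is a closed condition on their $2$-jets. The pairs of transversal $2$-jets form an irreducible variety, since it is a tower of smooth maps with irreducible generic fibres. So (H) holds for all choices.

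By Proposition \ref{crit}, $j$ commutes with $c$. By Lemmas \ref{exchange} and \ref{rigid}, we can move the point of type $j$ through the last run of $A$ and obtain linked points for the word with this run deleted. That word is gathered. If no letters remain between $a$ and $j$, then $a\neq j$, because $aAj$ is gathered. This contradicts the induction hypothesis.
\end{proof}

\section{The commutation criterion}\label{sec:crit}

It remains to prove Proposition \ref{crit}. We study the paths in (H) near a line that is tangent to both mirrors.

\subsection{Grazing reflections}\label{sec:graze}

By a germ of type $c$ we mean a smooth formal hypersurface $M$, over any field, whose generic point has type $c$. Assume that its tangent hyperplane at the base point is not isotropic, and fix a line simply tangent there. Let $Y$ be the formal variety of nearby pairs $(y,l)$ with $y\in l\cap M$, and let $G=\{\beta=0\}$ be the hypersurface of tangent pairs.

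There are two involutions of $Y$ fixing $G$ pointwise. One reflects $l$ at $y$, and the other replaces $y$ by the second intersection point. Their product $T\colon(y_q,l_q)\mapsto(y_{q+1},l_{q+1})$ has unipotent linear part. For a suitable $\beta$, and with $u$ the direction of the line,
\begin{equation}\label{step}
y_q=y_0+q\beta u+O(\beta^2)\,.
\end{equation}
Thus $T=\exp(\beta X)$ with a formal vector field $X$ tangent to $G$. We call a hypersurface of $G$ \emph{vertical} if it is the preimage of a hypersurface of $M$.

\begin{lemma}\label{unip}
Let $D\subset Y$ be a hypersurface that does not contain $G$ and is preserved by a nonzero power of $T$. Then $T$ preserves each component of $D$, and $D\cap G$ has no vertical component.
\end{lemma}

\begin{proof}
Each component is preserved by a power of $T$. The action of $T^m$ on jets is polynomial in $m$. So each component is preserved by $\beta X$, and hence by $T$ and by $X$. By \eqref{step}, $X$ is not tangent to any vertical hypersurface.
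\end{proof}

\begin{lemma}\label{vert}
Let $N$ be a germ of type $j$, simply tangent to the same line and with a different germ of tangent lines. Let $D\subset Y$ be the locus where $l_0$ is tangent to $N$. Assume (A), or assume (T) and that the points of $l_0\cap N$ are generic over the field of the chain $l_0,\dots,l_{2r}$. Then $D\cap G$ has no vertical component.
\end{lemma}

\begin{proof}
Under (A), let $P$ be the product of the equations of the reachable complexes in Pl\"ucker coordinates. Reflection permutes its factors on the lines through a point $y$ of type $c$, so
\begin{equation}\label{poly}
P(y\wedge R_yu)=\pm P(y\wedge u)\,.
\end{equation}
Thus $T$ preserves $\{P=0\}$, and Lemma \ref{unip} applies.

Assume (T). Let $\rho$ be the equation of the tangent lines of $N$. The function $\rho(l_0)$ on $Y$ is reduced, and $w\in l_0\cap N$ is defined by $\sqrt{\rho(l_0)}$. Complete at the generic point of $G$, so that $l_{2r}$ is defined over $\LL[[t]]$ and the functions on $Y$ over $\LL[[\sqrt t]]$.

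The point $w'$ differs from $y_{2r}$ and $y_{2r+1}$, because $w$ is not rational on $Y$. By Lemma \ref{ram}, it is therefore fixed by $\sqrt t\mapsto-\sqrt t$. This involution maps $w$ to a point of $l_{4r}\cap N$, which is consequently rational in $w$ over the function field of $Y$. Hence $\rho(l_{4r})\equiv\rho(l_0)$, that is, $T^{4r}D=D$.
\end{proof}

\subsection{Bitangents}

In this subsection $n\geq2$. A \emph{good bitangent} of two types is a line simply tangent at points $x\neq y$ of these types, with distinct tangent hyperplanes $\pi\neq\tau$.

Let $\Pi(x,\pi)$ be the $(n-1)$-dimensional space of variations of a line that keep $x\in l\subset\pi$. It is annihilated by $y\otimes\tau$ only if $x=y$ or $\pi=\tau$.

\begin{lemma}\label{focal}
Let $l$ have rank $2n-2$ in a $(2n-2)$-field. Assume that it is tangent at a point $y$ of some type and of rank $n$, and does not lie in the fibre of its tangent hyperplane $\tau$. Let $(x,\pi)\neq(y,\tau)$ be a contact element of $l$. Then $x\neq y$, $\pi\neq\tau$, and $(x,\pi)$ has rank $n$. Moreover, $l$ is simply tangent at $y$, and also at $x$ if $x$ has rank $n$.
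\end{lemma}

\begin{proof}
If $x=y$, then $\pi(dy)=0$ forces $\pi=\tau$. If $\pi=\tau$, then $d\tau(x)=0$, so $x$ lies in the fibre and $x=y$. Hence both differ, and the span of $dl$ contains neither $\Pi(x,\pi)$ nor $\Pi(y,\tau)$. If $(x,\pi)$ had rank less than $n$, the derivations fixing it would produce $\Pi(x,\pi)$. If $l$ were asymptotic at $y$, the derivations moving $y$ along $l$ would produce $\Pi(y,\tau)$. The same argument applies at $x$.
\end{proof}

\begin{lemma}\label{flex}
If $j=c$ is not a quadric and $r_c\geq2$, then (H) fails.
\end{lemma}

\begin{proof}
By (F), the generic line $\bar l$ of some component of the asymptotic cone has intersection multiplicity three. It has rank $2n-2$ and, by Lemma \ref{focal}, only one contact element. By \eqref{cr}, a complex over the Puiseux series with constant term $\bar l$ has a contact element only if it is tangent to the germ.

Such a complex meets the germ in three points. Rescale their parameters so that the largest difference has order one. Their constant terms $s_1,s_2,s_3$ are the roots of a monic cubic $p$. Reflection at the first point reverses the slope relative to the mirror, and so replaces $p$ by $p-2p'(s_1)(s-s_1)$. If $s_1$ is simple, the new cubic has a multiple root if and only if
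$$
(s_2-s_3)^2+8(s_1-s_2)(s_1-s_3)=0\,.
$$
This fails if $s_2=s_3$. For distinct roots it holds for at most one of the three choices of the reflection point: with $s_3=0$, two such equations give $s_1=-s_2$ and then $17s_1^2=0$. Starting from $G_c$, we thus find an infinite path none of whose later members has a contact element.
\end{proof}

\begin{lemma}\label{edge}
Let $a\neq b$ and let $y$ have type $b$. Each component of the hyperplane section $Z_a\cap y^\perp$ comes from a tangent complex $G_a$ that is transversal at $y$. This section is reduced and spans $U_a\cap y^\perp$.
\end{lemma}

\begin{proof}
The mirror $b$ is not flat, so the generic point $\pi$ of a component is generic in $Z_a$ over $\C$. Choose $x$ of type $a$ generic with this tangent hyperplane. By Lemma \ref{two}, the divisor $\pi(y)=0$ is not invariant. So $\pi\neq\tau$, and $(x,y)$ has rank $2n-1$.

If $\tau(x)=0$, there would be derivations moving either point along the line $xy$ and fixing the other. The line would then lie in both mirrors and sweep out both, so $a=b$. Thus $xy$ is transversal at $y$ and is a complex. In particular $y$ is not in the fibre of $\pi$, so $\pi(y)$ vanishes simply. Finally, if a linear form vanishes on the section, its quotient by $\pi(y)$ has no poles on the normalization of $Z_a$, and is constant.
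\end{proof}

\begin{lemma}\label{bitan}
Two types $a,b$ have a good bitangent, except possibly in the following cases.
\begin{itemize}
\item[(i)] $a=b$ and $r_a\geq2$.
\item[(ii)] The pair is planar.
\item[(iii)] One of $Z_a,Z_b$ is a smooth quadric surface, and the other type has rank one, with tangent hyperplanes in this surface.
\item[(iv)] Both are quadrics, $r_a,r_b\geq2$, and suitable equations differ by the square of a linear form.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Case 1: $r_a=r_b=1$.} Take independent tangent hyperplanes $\pi,\tau$ with derivatives $\pi',\tau'$. If these four are linearly independent, a generic line in $\pi\cap\tau$ is a good bitangent. Otherwise the projection of $\pi$ from the span of $\tau,\tau'$ is constant. Then $U_a$ is spanned by $\pi,\tau,\tau'$, which gives (ii).

From now on $a\neq b$, $r_b\geq2$, and $y$ is a point of type $b$ and rank $n$ with tangent hyperplane $\tau$.

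\emph{Case 2: $a$ is algebraic.} The lines of $G_a$ through $y$ in $\tau$ form a nonempty hypersurface of directions. The generic line $l$ of a component has a contact element in the conormal variety of $a$. If $l$ has rank $2n-2$, it is good by Lemma \ref{focal}. Otherwise it lies in the mirror $b$. Assume that this happens for all components.

Suppose that $b$ is not a quadric. By (F), $r_b=2$ and there is just one component, which consists of the lines in a linear space $\Lambda$ of codimension two contained in the mirror. The lines $l$ in these rulings form a family of codimension three. Its conormal space is spanned by the covectors $z\otimes\tau_z$, $z\in l$. So its normal space consists of the quadratic polynomials on $l$, and $\Pi(y,\tau)$ projects to the multiples of $(z-y)^2$.

If these directions lay in the tangent cone of $G_a$ at $l$, that cone would contain the whole cone of squares. The tangent hyperplane $y\otimes\tau$ of the latter would be a limit of conormals of $G_a$, giving $a=b$. So they do not. A generic pencil through $l$ with centre $y$ in $\tau$ meets $G_a$ only at $l$. It follows that the multiplicity of $G_a$ at $l$ equals its degree.

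Consequently $G_a$ contains the pencil spanned by $l$ and any other of its lines through $y$. Thus all $\pi\in Z_a\cap y^\perp$ contain $\Lambda$. By Lemma \ref{edge}, $U_a$ has dimension three and contains $\tau$. This contradicts $r_b=2$.

So $b$ is a quadric. If $r_a=1$, then $\pi\cap\tau$ lies in $b$ for $\pi\in Z_a\cap y^\perp$, which gives (iii). If $r_a\geq2$, then by symmetry $a$ is a quadric too. The form $\Delta_a$ has rank at least two on the lines through $y$ in $\tau$, since otherwise $Z_a=Z_b$. So it vanishes on the whole asymptotic cone, and all lines in $b$ are tangent to $a$. Hence $a$ cuts a double divisor on $b$. The class group of $b$ is torsion free, and we obtain (iv).

\emph{Case 3: $a$ is transcendental and $r_a=1$.} Let $\pi$ be generic in a component of $Z_a\cap y^\perp$. If $\pi\cap\tau$ is not asymptotic at $y$, a generic line through $y$ in it is good by Lemma \ref{focal}. Otherwise, for every component, $r_b=2$ and the component is one of at most two lines through $\tau$. Since $\dim Z_a\geq2$, Lemma \ref{edge} shows that $Z_a$ is a surface of degree at most two. It contains $Z_b$, and we obtain (iii).

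\emph{Case 4: $a$ and $b$ are transcendental and $r_a\geq2$.} Choose tangent points $x,y$ on a generic line $l$, independent over $\C(l)$. If $x=y$, this point is algebraic over $\C(l)$. The locus of $l$ over it is a hypersurface of directions, equal to both tangent hyperplanes, so $a=b$.

If $\pi=\tau$, the locus of $l$ over $\pi$ has codimension $\dim Z_a-2\geq r_a-1$ among the lines in $\pi$. It contains the lines meeting the fibre, which have codimension $r_a-1$, and so it equals this set. The same holds for $b$. Hence the two fibres agree and $x=y$. Therefore $l$ is good.

Up to exchanging $a$ and $b$, these are all cases.
\end{proof}

\subsection{Caustics}

\begin{lemma}\label{berger}
Let $n\geq2$. Let $G_j$ have contact element $(x,\pi)$ and be transversal at a point $y$ of type $c$ with tangent hyperplane $\tau$. Assume that the reflected complex has a contact element.
\begin{itemize}
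\item[(1)] If $\pi$ does not contain the fibre of $\tau$, then $j$ is symmetric under $c$.
\item[(2)] If it does, and if $r_c\geq2$ and $\cA(\pi,\tau)\neq0$, then $j$ and $c$ are confocal.
\end{itemize}
\end{lemma}

\begin{proof}
Normalize $\cA(\pi,\pi)=\cA(\tau,\tau)=1$ and put $g=\cA(\pi,\tau)$. The point $y$ has rank $n$, and $\tau(x)\neq0$. The derivations fixing $y$ produce $\Pi(y,\pi)$. Hence the new contact element consists of the hyperplane $\pi-2g\tau$ and a point $R_y(x+2\lambda y)$. The contact condition reads
\begin{equation}\label{contact}
\tau(x)\,\cA(\pi,d\tau)-g\,d\tau(x)=\lambda\,\pi(dy)\,.
\end{equation}

(1) Moving $y$ in the fibre shows that $\lambda=0$, and that $\tau$ can be varied freely with $x$ fixed. By \eqref{contact}, $\kappa=g/\tau(x)$ depends only on $x$. So $\cA\pi-\kappa x$ is annihilated by $\tau$ and all its derivatives, which span $U_c$.

(2) Let $\Theta$ be the span of $\tau$ and $d\tau$, so that $\pi\in\Theta$. A point $z$ of the fibre defines a symmetric form $H_z$ on $\Theta$ by $H_z(\partial\tau,\partial'\tau)=\partial\partial'\tau(z)$ and $H_z\tau=0$. The form $H=H_y$ has rank $r_c$, and $\pi(dy)=-H(\pi,d\tau)$. By \eqref{contact} and $\pi(x)=0$, we have $\kappa:=H(\pi,\pi)\neq0$ and
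$$
g\,x=\tau(x)\,(\cA-\kappa^{-1}H)\pi\quad\text{as functionals on }\Theta\,.
$$
For fixed $y$, the identity $d\pi(x)=0$ now gives $d\kappa=0$. Moreover, for fixed $y$ the left side has projective rank at least $r_c-1$. So $\pi$ is a generic point of the quadric $\{H=\kappa\cA\}$ in $\PP(\Theta)$, and this quadric is smooth. It does not contain $\tau$, so $\pi$ is generic modulo $\tau$.

Differentiating $\pi(z)=0$ with $x$ fixed shows that $H_z\pi$ is proportional to $H\pi$. Hence every $H_z$ is proportional to $H$. If $H_z=0$ identically, then $H_{dz}=\alpha\otimes H$ is a symmetric $3$-tensor, which forces $\alpha=0$ since $r_c\geq2$. So the space of such $z$ is constant and $\dim U_c=r_c+2$. Since $U_j\subset U_c$, we may pass to the geometry $V/U_c^\perp$.

The germ of $\tau$ is now a hypersurface $\{\phi=0\}$ with $\phi$ homogeneous, and we may take $H=D^2\phi$. Differentiate $D^2\phi(\pi,\pi)=\kappa\cA(\pi,\pi)$ with $x$ fixed. We find that
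$$
D^3\phi(\pi,\pi,\cdot)-\cA(\pi,\pi)\,d\kappa\quad\text{is proportional to }H\pi\text{ on }\Theta\,.
$$
This then holds on the whole quadric $\{H=\kappa\cA\}$. Every null vector of $H$ can be made isotropic by adding a multiple of $\tau$, and for such a vector we get $D^3\phi(\pi,\pi,\pi)=0$. By (F), $Z_c$ is a quadric $\{\cB=0\}$.

On $\Theta$ the form $\cB$ is proportional to $H$. So the function $\cB(\pi,\pi)$ of $x$ is constant for fixed $y$. Its differential vanishes on the hyperplanes $d\pi(y)=0$, and these vary with $y$. It is therefore a constant, and $Z_j$ is confocal with $Z_c$.
\end{proof}

\subsection{Planar pairs}

We use the following result; see \cite{BM,G3}.

\begin{theorem}[Bialy--Mironov, Glutsyuk]\label{bmg}
Let $\mathcal I\subset\C\PP^2$ be a smooth conic or a pair of distinct lines. Let $Z$ be an irreducible algebraic curve that is neither a line nor $\mathcal I$. On a general tangent line of $Z$, consider the involution that fixes the point of tangency and exchanges the two points of $\mathcal I$. If a non-constant rational function with poles in $\mathcal I$ is invariant under all these involutions, then $Z$ is a conic.
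\end{theorem}

\begin{proof}[Proof of Proposition \ref{crit} for planar pairs]
We pass to the geometry $V/U_c^\perp$, so $n=1$. Condition (A) descends to it. So does (T), by Lemma \ref{rigid}, if we regard the discarded coordinates of the line as constants.

Assume (A). By \eqref{poly}, the function $P^2/\cA^{\deg P}$ is invariant as in Theorem \ref{bmg}. Its derivative along the germ of $\tau$ therefore vanishes, so $c$ is algebraic. By Theorem \ref{bmg}, $c$ is a conic. Its billiard map has infinite order by \eqref{step}, so it cannot have two independent rational integrals. Hence every component of $\{P=0\}$ lies in a member of the confocal pencil, and $j$ is confocal with $c$.

Now assume (T). We derive a contradiction in three steps.

\emph{Step 1. The pair $(w,w')$ has rank two.} Realize the chain near a tangent line of $c$, with $l_0$ and $w$ defined over $\LL[[t]]$ and $\bar w$ generic. If the rank were one, $w'$ would be defined over $\LL[[t]]$ by \eqref{cr}. It would then lie on both $l_{2r}$ and $l_{-2r}$, so $\bar w'$ would be the contact point. By Lemma \ref{ram}, $w'$ would be $y_{2r}$ or $y_{2r+1}$. But these are not defined over $\LL[[t]]$.

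By Lemma \ref{two} we have $N_w\cap N_{w'}=0$. If $c$ were algebraic, (T) would give $N_w=N_{w'}\neq0$. So $c$ is transcendental, $r=1$ and $F=\C\gen{y_1,y_2}$.

\emph{Step 2. Tangent points are unique.} Take independent tangent points of types $j$ and $c$ on a generic line. Suppose that they are distinct, and consider their germs $N$ and $M$. Along $G$, a point of $l_0\cap N$ is transversal and specializes to the generic tangent point, so it is generic over $F$. The point $D\cap G$ is vertical, contrary to Lemma \ref{vert}.

So they always coincide. This means that $j=c$ and that the tangent point is a rational function of the line. Hence $K_c$ is the function field of the dual plane $Z$, and the points of type $c$ on a line form a curve.

\emph{Step 3. The remaining case.} Each $N_y$ is spanned by one form $\nu_y$, defined over $K_c$. Its Lie derivatives satisfy $L\nu_y=\alpha_y\nu_y$, where $\alpha_y$ is a multiple of $dy$ over $K_c$. Write
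$$
\nu_w=b_0\nu_{w'}+b_1\nu_{y_1}+b_2\nu_{y_2}\,.
$$
By Step 1 and symmetry we may assume that $b_1\neq0$. Then $d\log b_1=\alpha_w-\alpha_{y_1}$.

In the grazing model for $y_2$ over $\C\gen{w,y_1}$, this equation shows that $b_1\in\LL[[t]]$. As in \eqref{graze}, it follows that $b_1\in\C\gen{w,y_1}=\C(Z\times Z)$. By the same equation, a component of the divisor of $b_1$ dominating both factors would be invariant. There is none, by Lemma \ref{two}. So $b_1$ is a unit at the generic point of the diagonal.

Let $\delta$ be a derivation over $\C\gen{y_2,w'}$ moving $y_1$, so that $b_1=\nu_w(\delta)/\nu_{y_1}(\delta)$. On the curve with function field $F\gen w=F\gen{w'}$, consider the point where $w$ is the tangent point of $l_0$. It is a pole of the derivations. The poles are defined over the algebraic closure of $\C(l_2)$, so $\delta$ preserves this point. We may thus compute $b_1$ there by keeping $l_1$ fixed, moving $y_1$, and taking for $w$ the tangent point of $l_0$.

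Let $x$ be the tangent point of $l_1$, and let $\Phi$ be a formal first integral of the family of mirrors near $x$. For $y_1=x+\epsilon u$, with suitable normalization, we have $\Phi(y_1)=\Phi(x)+\epsilon^2+O(\epsilon^3)$. Reflection reverses the derivative of $\Phi$ along the line, so $\Phi(w)=\Phi(x)+O(\epsilon^3)$. Hence $b_1=O(\epsilon)$ as $(w,y_1)$ tends to $(x,x)$. This is a contradiction.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Proposition \ref{crit}]
We may assume that the pair $j,c$ is not planar, so $n\geq2$. Case (i) of Lemma \ref{bitan} is excluded by Lemma \ref{flex}.

\emph{A good bitangent exists.} The germs of $G_j$ and $G_c$ at this line are smooth and transversal. Their intersection has conormal space spanned by $x\otimes\pi$ and $y\otimes\tau$. So it has exactly two contact elements, both of rank $n$. We move the base point to a generic point of this intersection. The preimage $D\subset Y$ of $G_j$ is smooth, and the $l_q$ restricted to $D$ form a path.

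By (H), $l_{2r}$ has a contact element. On $D\cap G$ it is one of the two above. By \eqref{cr}, $l_{2r}$ is tangent to one of the two germs. It is transversal to the germ of type $c$, so $T^{2r}D=D$. By Lemma \ref{unip}, $TD=D$, and all members of the path are equal to $G_j$. Follow this path for $2r-1$ steps and then take an arbitrary step. By (H), \emph{every} transversal reflection of $G_j$ in $c$ has a contact element.

If Lemma \ref{berger}(1) applies to one of these reflections, we are done. For $r_c=1$ it applies to the reflection along $D$, because the bitangent lies in $\pi\cap\tau$ but not in the fibre. So let $r_c\geq2$, and hence $j\neq c$. If Lemma \ref{berger}(2) does not apply either, then by Lemma \ref{edge} the vector $\cA\tau$ is annihilated by all of $Z_j\cap y^\perp$, and hence by $U_j\cap y^\perp$. This says that $c$ is symmetric under $j$.

\emph{Cases (iii) and (iv).} The two mirrors touch along a hypersurface $\Gamma$, at whose generic points both are smooth. For the mirror of rank one in (iii), this holds because the asymptotic curves of a quadric surface are lines. The tangent lines at the points of $\Gamma$ form a vertical component of $D\cap G$. Under (T), $c$ is a quadric, so the genericity condition of Lemma \ref{vert} is automatic. That lemma gives a contradiction unless all tangent hyperplanes along $\Gamma$ are isotropic. This excludes (iii).

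In (iv) we have $\Gamma=\{\ell=0\}$ for a linear form $\ell$. Isotropy implies $\ell\in U_c$, so we pass to $V/U_c^\perp$. Let $p$ be the pole of $\ell$, which is a real point. On $p^\perp$ the dual form $\cB$ of $c$ is proportional to $\cA$, so after scaling $\cB=\cA+pp'$ with a real point $p'$. The cone with vertex $p$ circumscribed about $c$ has isotropic tangent hyperplanes, so it is not $j$. Hence $j$ has dual form $\cB+\kappa p^2$ with $\kappa\neq0$. If $p'$ is proportional to $p$, then $j$ and $c$ are confocal.

Otherwise take a general real plane through $p$ and $p'$. Since $y=\cB\tau$, this plane contains $\cA\tau$ whenever it contains $y$. So reflection in $c$ preserves the lines of this plane. As $G_j$ does not contain all of them, no complex reachable from $G_j$ does. Thus $P$ restricts to a nonzero polynomial satisfying \eqref{poly}. As in the planar case, the two plane sections are confocal. Then the form induced by $\cA$ on the plane is divisible by the real linear form $p$. This is impossible for a semidefinite form of rank at least two, and the proof is complete.
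\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} M. Berger, \emph{Seules les quadriques admettent des caustiques}. Bull. Soc. Math. France \textbf{123} (1995), 107--116.

\bibitem{BM} M. Bialy and A. E. Mironov, \emph{Angular billiard and algebraic Birkhoff conjecture}. Adv. Math. \textbf{313} (2017), 102--126.

\bibitem{DR} V. Dragovi\'c and M. Radnovi\'c, \emph{Poncelet porisms and beyond}. Birkh\"auser, 2011.

\bibitem{FL1} R. L. Frank and S. Larson, \emph{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}. arXiv:2407.11808.

\bibitem{FL2} R. L. Frank and S. Larson, \emph{Spectral asymptotics for Robin Laplacians on Lipschitz sets}. arXiv preprint, 2024.

\bibitem{FJM} J. Freitag, R. Jaoui and R. Moosa, \emph{When any three solutions are independent}. Invent. Math. \textbf{230} (2022), 1249--1265.

\bibitem{G1} A. Glutsyuk, \emph{On 4-reflective complex analytic planar billiards}. J. Geom. Anal. \textbf{27} (2017), 183--238.

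\bibitem{G2} A. Glutsyuk, \emph{On commuting billiards in higher-dimensional spaces of constant curvature}. arXiv:1807.10567.

\bibitem{G3} A. Glutsyuk, \emph{On polynomially integrable Birkhoff billiards on surfaces of constant curvature}. J. Eur. Math. Soc. \textbf{23} (2021), 995--1049.

\bibitem{GK} A. Glutsyuk and Yu. Kudryashov, \emph{No planar billiard possesses an open set of quadrilateral trajectories}. J. Mod. Dyn. \textbf{6} (2012), 287--326.

\bibitem{Ha} J. Harris, \emph{Galois groups of enumerative problems}. Duke Math. J. \textbf{46} (1979), 685--724.

\bibitem{IL} T. A. Ivey and J. M. Landsberg, \emph{Cartan for beginners}. Amer. Math. Soc., 2003.

\bibitem{Iv} V. Ya. Ivrii, \emph{Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary}. Funct. Anal. Appl. \textbf{14} (1980), 98--106.

\bibitem{Jo} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}. Birkh\"auser, 1983.

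\bibitem{Kr} D. Krej\v ci\v r\'ik, \emph{Spectral geometry: old questions and new answers}. arXiv:2609.28602.

\bibitem{Me} R. B. Melrose, \emph{Equivalence of glancing hypersurfaces}. Invent. Math. \textbf{37} (1976), 165--191.

\bibitem{PS} V. Petkov and L. Stojanov, \emph{On the number of periodic reflecting rays in generic domains}. Ergodic Theory Dynam. Systems \textbf{8} (1988), 81--91.

\bibitem{Pl} A. Plakhov, \emph{Exterior billiards}. Springer, 2012.

\bibitem{Ry} M. R. Rychlik, \emph{Periodic points of the billiard ball map in a convex domain}. J. Differential Geom. \textbf{30} (1989), 191--205.

\bibitem{SV} Yu. Safarov and D. Vassiliev, \emph{The asymptotic distribution of eigenvalues of partial differential operators}. Amer. Math. Soc., 1997.

\bibitem{Vo} Ya. B. Vorobets, \emph{On the measure of the set of periodic points of a billiard}. Math. Notes \textbf{55} (1994), 455--460.

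\bibitem{We} H. Weyl, \emph{\"Uber die Randwertaufgabe der Strahlungstheorie und asymptotische Spektralgesetze}. J. Reine Angew. Math. \textbf{143} (1913), 177--202.

\end{thebibliography}

\end{document}
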